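\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\bR}{\mathbf R}
\newcommand{\Pc}{\mathcal P}
\newcommand{\Bc}{\mathcal B}
\newcommand{\Cc}{\mathcal C}
\newcommand{\Gc}{\mathcal G}
\newcommand{\Ec}{\mathcal E}
\newcommand{\A}{\mathscr A}
\newcommand{\kk}{\mathsf k}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
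\DeclareMathOperator{\Ent}{Ent}

\title{Large deviations for Coulomb Langevin dynamics\\ in three dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider $N$ charges with inertia, friction and velocity noise on the three-dimensional torus, repelling each other through the Coulomb force without cut-off. On any time interval we prove a large deviation upper bound at speed $N$ for the empirical measure of the trajectories. A matching lower bound holds at every law whose spatial density satisfies an integrability condition. We also prove the mean-field limit towards the Vlasov--Poisson--Fokker--Planck system assuming only that the initial entropy and energy are of order $N$. The proofs rest on an exponential martingale bound for the energy and on a comparison of the spread of close encounters with an epidemic.
\end{abstract}

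\section{Introduction}

This paper concerns the rare events, as $N\to\infty$, of the Langevin system
\begin{equation}\label{eq:SDE}
\begin{cases}
\mathrm dx_i^t=v_i^t\dd t,\\
\mathrm dv_i^t=(F_i^t-v_i^t)\dd t+\sqrt{2\sigma}\dd w_i^t,
\end{cases}
\qquad F_i^t:=\frac1N\sum_{j\ne i}K(x_i^t-x_j^t),\qquad 1\le i\le N.
\end{equation}
Here $z_i=(x_i,v_i)$ takes values in $\T^3\times\R^3$, the temperature $\sigma>0$ is fixed, and $K$ is the periodic repulsive Coulomb force, of size $|x|^{-2}$ at the origin. The $w_i$ are standard Brownian motions, independent of each other and of the initial data. The expected limit is the Vlasov--Poisson--Fokker--Planck (VPFP) system
\begin{equation}\label{eq:VPFP}
\partial_tf+v\cdot\nabla_xf+\nabla_v\cdot\big((K*\rho-v)f\big)=\sigma\Delta_vf,\qquad \rho=\int f\dd v.
\end{equation}
Fix any $T>0$ and let $\mu_N:=\frac1N\sum_i\delta_{z_i}$ be the empirical measure of the trajectories on $[0,T]$. For initial data of Gibbs type we prove that every Borel set $B$ satisfies
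\[
-\inf_{B^\circ\cap\A}I\le\liminf_{N\to\infty}\frac1N\log\P(\mu_N\in B)\le\limsup_{N\to\infty}\frac1N\log\P(\mu_N\in B)\le-\inf_{\overline B}I,
\]
where $I$ is the explicit functional \eqref{eq:I} and $\A$ is the class \eqref{eq:A}. The estimates behind the upper bound also give the mean-field limit from a bound on the initial free energy alone, with no regularity assumption on the limit.

\subsection{Background}

For regular interactions, large deviations of mean-field diffusions go back to Dawson and G\"artner \cite{DG}. Degenerate noise is covered by \cite{BDF}, and the rate function of the Vlasov--Fokker--Planck equation is related to its GENERIC structure in \cite{DPZ}. The known results for singular interactions concern first-order systems. They include interactions with exponential integrability \cite{HHMT}, point vortices \cite{CG}, and the sub-Coulomb Riesz flows treated by Hess-Childs \cite{HC}. In all of these the noise acts on the positions. The same is true in the work of Fournier, Hauray and Mischler \cite{FHM}, who derive the mean-field limit of point vortices from an $O(N)$ entropy bound.

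For second-order Coulomb systems even the law of large numbers is recent. It was first obtained with an $N$-dependent cut-off \cite{CCS,HLP}. Without cut-off, Bresch, Jabin and Soler \cite{BJS} derived the repulsive VPFP system in two dimensions for short times. The duality method of \cite{BDJ} treats square-integrable forces, and Duerinckx and Jabin \cite{DJ} extended it to the planar Coulomb force. In three dimensions, Feng and Wang \cite{FW} obtained the mean-field limit for VPFP using a modulated Gibbs measure. Jiang and Wu \cite{JW1,JW2} prove quantitative propagation of chaos for Vlasov--Riesz--Fokker--Planck systems, and Nam and Nguyen \cite{NN} treat all sub-Coulomb forces with small noise.

These works describe typical behaviour. To our knowledge, two problems have remained open for \eqref{eq:SDE}. The first is to estimate events of probability $e^{-cN}$. The second is to pass to the limit under the physical bounds of finite entropy and energy per particle, which are the bounds under which DiPerna and Lions \cite{DL} construct global solutions of Vlasov--Poisson type equations. Both require control of the singular force under laws which may be very far from a product. We solve the second problem. For the first we prove a general upper bound and show that it is sharp on $\A$.

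\subsection{Setup}

Let $\T^3=\R^3/\mathbb Z^3$ and let $|x|$ be the distance from $x$ to $0$. Let $g$ solve $-\Delta g=\delta_0-1$, with the additive constant chosen so that $g\ge0$, and set $K=-\nabla g$. Then
\[
|K|\le C\kk,\qquad \kk(x):=|x|^{-2},\qquad \kk(0):=\infty .
\]
The energy per particle is
\[
H_N:=\frac1{2N}\sum_i|v_i|^2+\frac1{2N^2}\sum_{i\ne j}g(x_i-x_j).
\]
For a probability measure $f$ on $\T^3\times\R^3$ with spatial marginal $\rho$, put $\Ec(f):=\frac12\iint g(x-y)\dd\rho(x)\dd\rho(y)$ and $H(f):=\frac12\int|v|^2\dd f+\Ec(f)$.

Let $\Omega$ be the space of continuous paths $z=(x,v):[0,T]\to\T^3\times\R^3$ with $\dot x=v$, with the uniform topology and the canonical filtration. Spaces of probability measures carry the bounded Lipschitz metric. For $\mu\in\Pc(\Omega)$, let $\mu^t$ and $\rho_\mu^t$ be the laws of $z^t$ and $x^t$, and let $E_\mu^t:=K*\rho_\mu^t$. We call $\mu$ \emph{admissible} if
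\[
\sup_{t\le T}H(\mu^t)<\infty\qquad\text{and}\qquad\int_0^T(\kk*\rho^t_\mu)(x^t)^2\dd t<\infty\quad\mu\text{-a.s.}
\]
Suppose that $\mu$ is admissible and that, under $\mu$,
\begin{equation}\label{eq:controlled}
\mathrm dv^t=\big(E_\mu^t(x^t)-v^t+b^t\big)\dd t+\sqrt{2\sigma}\dd B^t,
\end{equation}
where $b\in L^2(\mathrm dt\otimes\mu)$ is progressively measurable and $B$ is a Brownian motion for the canonical filtration. Then $b$ is unique, and the \emph{action} of $\mu$ is
\[
A(\mu):=\frac1{4\sigma}\E_\mu\int_0^T|b^t|^2\dd t .
\]
In all other cases $A(\mu):=\infty$. Thus $A(\mu)=0$ means that $\mu$ is a finite-energy solution of the McKean--Vlasov equation attached to \eqref{eq:VPFP}. We call such a $\mu$ a \emph{Lagrangian solution}.

\subsection{Main results}

The upper bound uses only the following property of the initial data.

\begin{assumption}\label{ass}
There are $\beta,C_0>0$ such that, for all $N$, the law of $(z_1^0,\dots,z_N^0)$ has a density bounded by $\exp(C_0N-\beta NH_N)$.
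\end{assumption}

We set
\begin{equation}\label{eq:I}
I(\mu):=J(\mu^0)+A(\mu),\qquad J(f):=-\lim_{\eps\to0}\limsup_{N\to\infty}\frac1N\log\P\big(\mu_N^0\in B_\eps(f)\big).
\end{equation}
We say that the initial data are of \emph{Gibbs type} if their density is
\begin{equation}\label{eq:Gibbs}
\frac1{\mathcal Z_N}\exp\Big(-\frac\theta{2N}\sum_{i\ne j}g(x_i-x_j)\Big)\prod_i\gamma(z_i),
\end{equation}
where $\theta>0$ and $\gamma\le Ce^{-c|v|^2}$ is a probability density. This includes thermal equilibrium. By Jensen's inequality $\mathcal Z_N\ge e^{-CN}$, so Assumption~\ref{ass} holds. The static large deviations of \eqref{eq:Gibbs} are classical, see for instance \cite{GZ}. With $\Ent$ denoting relative entropy and $j_0:=\inf_f\{\Ent(f|\gamma)+\theta\Ec(f)\}$, they give
\begin{equation}\label{eq:static}
\frac1N\log\mathcal Z_N\to-j_0,\qquad J(f)=\Ent(f|\gamma)+\theta\Ec(f)-j_0 .
\end{equation}
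The lower bound holds on the class
\begin{equation}\label{eq:A}
\A:=\Big\{\mu\in\Pc(\Omega)\ \Big|\ \int_0^T\!\!\int_{\T^3}(\kk*\rho_\mu^t)^2\dd\rho_\mu^t\dd t<\infty\Big\}.
\end{equation}
By the Hardy--Littlewood--Sobolev inequality, $\mu\in\A$ as soon as $\rho_\mu\in L^3([0,T],L^{9/5}(\T^3))$.

\begin{theorem}\label{thm:LDP}
Let Assumption~\ref{ass} hold.
\begin{enumerate}
\item\label{it:tight} The measures $\mu_N$ are exponentially tight in $\Pc(\Omega)$.
\item\label{it:upper} For every $\mu\in\Pc(\Omega)$ and every closed $F\subset\Pc(\Omega)$,
\[
\lim_{\eps\to0}\limsup_{N\to\infty}\frac1N\log\P\big(\mu_N\in B_\eps(\mu)\big)\le-I(\mu),\qquad
\limsup_{N\to\infty}\frac1N\log\P(\mu_N\in F)\le-\inf_FI .
\]
\item\label{it:lower} If the initial data are of Gibbs type, then for every open $O\subset\Pc(\Omega)$,
\[
\liminf_{N\to\infty}\frac1N\log\P(\mu_N\in O)\ge-\inf_{O\cap\A}I .
\]
\end{enumerate}
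\end{theorem}

\begin{remark}
For Gibbs-type data the theorem identifies the exact exponential cost of every $\mu\in\A$. It falls short of a complete large deviation principle: we prove no lower bound outside $\A$, and we do not claim that $I$ is lower semi-continuous. The lower bound in \cite{HC} is restricted in a similar way for non-logarithmic interactions.
\end{remark}

A \emph{strong solution} of \eqref{eq:VPFP} will mean a nonnegative distributional solution $\bar f\in C([0,T],L^1)$ with bounded spatial density and $\nabla_v\bar f\in L^1([0,T],L^\infty_xL^1_v)$.

\begin{theorem}\label{thm:MFL}
Suppose that the initial data have densities $p_N$ with
\begin{equation}\label{eq:free}
\sup_N\frac1N\int p_N\log p_N<\infty,\qquad \sup_N\int H_N\,p_N<\infty,
\end{equation}
and that $\mu_N^0$ converges in probability to a probability density $f_0$.
\begin{enumerate}
\item\label{it:limit} The laws of $\mu_N$ are tight, and every limit point is concentrated on Lagrangian solutions with initial datum $f_0$.
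\item\label{it:weak} The time marginals of these solutions have densities. If $f_0$ is bounded, they form a bounded distributional solution of \eqref{eq:VPFP}.
\item\label{it:unique} If \eqref{eq:VPFP} has a strong solution $\bar f$ on $[0,T]$ with datum $f_0$, then there is exactly one Lagrangian solution $\bar\mu$ with this datum. Its marginals are $\bar f^t$, and $\mu_N\to\bar\mu$ in probability.
\item\label{it:conc} If moreover Assumption~\ref{ass} holds and $J>0$ away from $f_0$, then for every $\eps>0$ there is $c>0$ such that $\P(\mu_N\notin B_\eps(\bar\mu))\le e^{-cN}$ for large $N$.
\end{enumerate}
\end{theorem}

\begin{remark}
Neither exchangeability nor a rate of chaoticity is assumed, and $\Ent(p_N|f_0^{\otimes N})$ may be of order $N$. The additional hypotheses of Item~\ref{it:conc} hold, for example, for independent particles with a bounded density $f_0$, conditioned on the likely event $\{H_N\le H(f_0)+1\}$.
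\end{remark}

\subsection{Overview}

The framework is the one of Hess-Childs \cite{HC}, which adapts the method of Kipnis and Olla \cite{KO} to singular interactions. Its key observation is that the dissipation of the energy is a multiple of the quadratic variation of the energy's martingale part. The energy therefore stays bounded up to arbitrarily small exponential probability. One then has to pass to the limit in the singular term only on a sublevel set of the energy, after which exponential martingales give the upper bound and tilting gives the lower bound.

The energy identity holds for \eqref{eq:SDE} as well. In \cite{HC}, however, it also controls a more singular pair energy, and symmetrization removes one power of the singularity from the force. Neither fact is available here. They are replaced by a superexponential estimate in the spirit of \cite{KOV}, Proposition~\ref{prop:near}. It says that, for most particles, the force exerted by neighbours within a small distance $\delta$ is small in $L^2(0,T)$.

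\subsubsection*{One particle}
A particle passing a charge at distance $r$ feels a force of size $r^{-3/2}$ in $L^2(0,T)$. By Liouville's theorem, a test particle in any given field makes such a passage with probability $O(r^2)$. The near field of any family of charges therefore has mean $O(\delta^{1/2})$ in this norm, provided that the average length of their trajectories is bounded. The energy bound supplies this. Averaging a singular force along trajectories is a classical device for Vlasov equations, see \cite{HJ}.

\subsubsection*{Many particles}
We would like to turn a positive fraction of the particles into test particles by Girsanov's theorem. Partial Girsanov transforms of finitely many particles were used by Jabir, Talay and Toma\v sevi\'c \cite{JTT}. In our setting the Girsanov cost has no exponential moments, so a particle can be decoupled only until its accumulated near field reaches a threshold. At that time we call it infected and restore its interactions with the other infected particles.

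We then know almost nothing about the infected particles, and a few of them might set off a cascade. But after the change of measure they receive no information about the healthy particles, except that these are still healthy. Whatever they do, the set of paths that they infect has small measure, and this gives a binomial bound. The argument resembles Sellke's construction for epidemics \cite{Se}. The change of measure costs $e^{CN}$ with $C$ independent of $\delta$, while each infection gains a power of $\delta$.

\subsubsection*{Layout}
Section~\ref{sec:energy} contains the energy bound and Section~\ref{sec:near} the superexponential estimates. The upper bounds are proved in Section~\ref{sec:upper}, Theorem~\ref{thm:MFL} in Section~\ref{sec:MFL}, and the lower bound in Section~\ref{sec:lower}.

\subsection{Notation}
\begin{itemize}
\item Constants $C$ may depend on $\sigma,T,\beta,C_0$. Any other dependence is shown by a subscript.
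\item $\|\cdot\|_t$ is the norm of $L^2(0,t\wedge T)$, and $\|\cdot\|:=\|\cdot\|_T$.
\item The lengths $\delta,r\le1$ are always powers of $2$, and $\kk_\delta(x):=\kk(x)\one_{|x|<\delta}$.
\item For $R\ge1$ and $z\in\Omega$, $\tau^R(z):=\inf\{t\le T:|v^t|\ge R\}$, with $\inf\emptyset=\infty$.
\end{itemize}

\section{Existence and energy bounds}\label{sec:energy}

We begin with the kinetic version of the estimate in \cite[Section 2]{HC}. Put $H_N^*:=\sup_{t\le T}H_N^t$.

\begin{proposition}\label{prop:energy}
If the initial positions are distinct, then \eqref{eq:SDE} has a unique strong solution on $[0,T]$, and almost surely no two particles meet. Under Assumption~\ref{ass} there are $c,C>0$ such that $\P(H_N^*>L)\le e^{-N(cL-C)}$ for all $L>0$ and all $N$.
\end{proposition}

\begin{proof}
The sublevel sets of $H_N$ are compact and contain no collision. So there is a unique solution up to the time $\zeta$ at which $H_N$ becomes unbounded. The work of the forces cancels the change in potential energy, and It\^o's formula gives
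\[
H_N^t-H_N^0-3\sigma t=M^t-\frac1N\sum_i\int_0^t|v_i^s|^2\dd s=M^t-\frac N{2\sigma}\langle M\rangle^t,
\qquad M^t:=\frac{\sqrt{2\sigma}}N\sum_i\int_0^tv_i^s\cdot\mathrm dw_i^s .
\]
Hence $\exp\big(\frac N\sigma(H_N^t-H_N^0-3\sigma t)\big)$ is a positive local martingale on $[0,\zeta)$. By the maximal inequality,
\[
\P\Big(\sup_{t\le T,\,t<\zeta}H_N^t>H_N^0+3\sigma T+L\Big)\le e^{-NL/\sigma}.
\]
Letting $L\to\infty$ shows that $\zeta>T$. Finally, Assumption~\ref{ass} and $g\ge0$ give
\[
\P(H_N^0>L)\le e^{C_0N-\beta NL/2}\int e^{-\beta NH_N/2}\le e^{CN-\beta NL/2}.\qedhere
\]
\end{proof}

We now split the force. For $\delta\le\frac14$, let $\chi_\delta$ be a standard radial mollifier supported in $\{|x|\le\delta/2\}$, and let $K^\delta:=K*\chi_\delta$. This kernel is smooth and odd. Since $K$ is harmonic away from the origin, $K^\delta(x)=K(x)$ for $|x|\ge\delta$. Writing $\rho_N:=\rho_{\mu_N}$, we have
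\begin{equation}\label{eq:split}
F_i=K^\delta*\rho_N(x_i)+\frac1N\sum_{j\ne i}(K-K^\delta)(x_i-x_j),\qquad |K-K^\delta|\le C\kk_\delta .
\end{equation}
We call the two terms the far field and the near field. On a sublevel set of the energy, the far field can essentially be treated as deterministic.

\begin{lemma}\label{lem:net}
For all $L$ and $\delta\le\frac14$ there is a finite set $\mathcal N_{L,\delta}$ of Lipschitz fields $E:[0,T]\times\T^3\to\R^3$, with $\sup_t\|E^t\|_{L^2(\T^3)}\le C_L$, such that for $N\ge1/\delta$ the event $\{H_N^*\le L\}$ is covered by the events
\[
\Cc_E:=\Big\{H_N^*\le L,\ \sup_{t,x}|K^\delta*\rho_N^t(x)-E^t(x)|\le1\Big\},\qquad E\in\mathcal N_{L,\delta}.
\]
\end{lemma}

\begin{proof}
Consider all far fields of configurations with $H_N^*\le L$ and $N\ge1/\delta$. They are uniformly bounded and uniformly Lipschitz in $(t,x)$, because $\frac1N\sum_i|v_i|\le\sqrt{2L}$. By the Arzel\`a--Ascoli theorem, finitely many of them form a $1$-net.

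Since $\Delta g\le1$, the function $\tilde g:=g*\chi_\delta*\chi_\delta$ satisfies $\tilde g\le g+1$. Also $\tilde g(0)\le C/\delta$. Therefore
\[
\|K^\delta*\rho_N\|_{L^2(\T^3)}^2=\frac1{N^2}\sum_{i,j}\tilde g(x_i-x_j)-\int g\le2L+1+\frac C{N\delta}.\qedhere
\]
\end{proof}

\section{Control of close encounters}\label{sec:near}

Assumption~\ref{ass} is in force throughout this section.

\subsection{One particle in a given field}

Let $E$ be a continuous field which is Lipschitz in $x$, uniformly in $t$. Let $P^E\in\Pc(\Omega)$ be the law of the solution of
\begin{equation}\label{eq:linear}
\mathrm dx^t=v^t\dd t,\qquad \mathrm dv^t=(E^t(x^t)-v^t)\dd t+\sqrt{2\sigma}\dd W^t,
\end{equation}
with initial density proportional to $e^{-\beta|v|^2/2}$. For each realization of $W$, the flow of \eqref{eq:linear} multiplies volume by $e^{-3t}$. So the density of $z^t$ is bounded independently of $E$, and
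\begin{equation}\label{eq:Liouville}
P^E\big(x^t\in D,\ |v^t|\le R\big)\le CR^3|D|\qquad\text{for all Borel }D\subset\T^3 .
\end{equation}

\begin{lemma}\label{lem:line}
Let $y:[0,T]\to\T^3$ be a $C^1$ curve of length $\ell$. Then $P^E$-almost surely $x^t\neq y^t$ for all $t$. Moreover, for all $\delta\le1$,
\[
\int\|\kk_\delta(x-y)\|_{\tau^R}\dd P^E\le C_R(1+\ell)\,\delta^{1/2}.
\]
\end{lemma}

\begin{proof}
Fix $r\le\delta$. Cut $[0,T]$ into at most $C(1+\ell)/r$ intervals, each of duration at most $r$, on each of which $y$ has length at most $r$. Let $n_r$ be the number of intervals containing a time $t<\tau^R$ with $|x^t-y^t|\le r$. At the left endpoint $s$ of such an interval, $|v^s|\le R$ and $|x^s-y^s|\le(R+2)r$. By \eqref{eq:Liouville}, the mean of $n_r$ is at most $C_R(1+\ell)r^2$. Letting $r\to0$ and then $R\to\infty$ gives the first claim.

For the second, $\kk_\delta\le\sum_{r\le\delta}4r^{-2}\one_{|x|\le r}$. Since $n_r$ is an integer,
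\[
\|\kk_\delta(x-y)\|_{\tau^R}\le\sum_{r\le\delta}4r^{-2}(rn_r)^{1/2}\le\sum_{r\le\delta}4r^{-3/2}n_r .
\]
It remains to take expectations.
\end{proof}

The next lemma is a stochastic form of the criterion used in \cite{ACF} to exclude blow-up of characteristics.

\begin{lemma}\label{lem:fast}
Let $a\ge1$, $R>2\sqrt a$, and $B:=\{\tau^R\le T,\ |v^0|^2+\|v\|_{\tau^R}^2\le a\}$. Then
\[
P^E(B)\le C_a\Big(1+\sup_t\|E^t\|_{L^2(\T^3)}\Big)R^{-1/2}.
\]
\end{lemma}

\begin{proof}
On $B$, let $s$ be the last time before $\tau^R$ at which $|v^s|=R/2$. Then $\tau^R-s\le4a/R^2$. Integrating \eqref{eq:linear} over $[s,\tau^R]$ and using the Cauchy--Schwarz inequality, we get
\[
\frac R2\one_B\le\frac{2\sqrt a}R\Big(\int_0^T|E^t(x^t)|^2\one_{|v^t|\le R}\dd t\Big)^{1/2}+\sqrt{aT}+2\sqrt{2\sigma}\sup_{t\le T}|W^t| .
\]
By \eqref{eq:Liouville}, the integral has mean at most $CR^3\sup_t\|E^t\|_{L^2(\T^3)}^2$.
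\end{proof}

\subsection{Changes of measure}

Fix $E$ and let $\bR:=(P^E)^{\otimes N}$, with driving Brownian motions $W_1,\dots,W_N$. We write $\bR[\cdot]$ for expectation under $\bR$ and view events as subsets of $\Omega^N$. If $u=(u_i)$ is progressively measurable and $\sum_i\|u_i\|^2<\infty$ almost surely, then
\[
Z^t(u):=\exp\Big(\frac1{\sqrt{2\sigma}}\sum_i\int_0^tu_i^s\cdot\mathrm dW_i^s-\frac1{4\sigma}\sum_i\|u_i\|_t^2\Big)
\]
is a positive local martingale. In particular $Z(u):=Z^T(u)$ has mean at most $1$.

\begin{lemma}\label{lem:Girsanov}
Let $u$ be as above, and let $\Bc$ be an event on which $\sum_i\|F_i-E(x_i)-u_i\|^2\le\lambda N$. Then
\[
\P(\Bc)\le e^{C(1+\lambda)N}\,\bR[Z(u)\one_\Bc]^{1/2}.
\]
\end{lemma}

\begin{proof}
By Proposition~\ref{prop:energy} and Lemma~\ref{lem:line}, there are no collisions under either $\P$ or $\bR$. On the event that all distances stay above $1/n$, we may replace $K$ by a smooth kernel and apply Girsanov's theorem. Let $n\to\infty$, and put $c_i:=F_i-E(x_i)-u_i$. We find that the law of \eqref{eq:SDE} has density $D_NZ(u+c)$ with respect to $\bR$, where $D_N\le e^{CN}$ is the ratio of the initial densities. Expanding the squares shows that
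\[
Z(u+c)=Z(u)^{1/2}Z(u+2c)^{1/2}\exp\Big(\frac1{4\sigma}\sum_i\|c_i\|^2\Big).
\]
We conclude by the Cauchy--Schwarz inequality, since $\bR[Z(u+2c)]\le1$.
\end{proof}

Given $R$, $\delta\le\frac14$ and $\eta\in(0,1]$, define
\begin{equation}\label{eq:U}
U_i^t:=\frac1N\sum_{j\ne i}\|\kk_\delta(x_i-x_j)\|_{t\wedge\tau^R(z_i)},\qquad
\tau_i:=\tau^R(z_i)\wedge\inf\{t\le T:U_i^t\ge\eta\}.
\end{equation}
The function $t\mapsto U_i^t$ is continuous and nondecreasing. By \eqref{eq:split},
\begin{equation}\label{eq:before}
\|F_i-E(x_i)\|_{\tau_i}\le C\qquad\text{on }\Cc_E .
\end{equation}
Let $Z_*:=Z(u)$ for $u_i:=(F_i-E(x_i))\one_{t>\tau_i}$. Lemma~\ref{lem:Girsanov} then gives, for every event $\Bc$,
\begin{equation}\label{eq:star}
\P(\Cc_E\cap\Bc)\le e^{CN}\,\bR[Z_*\one_\Bc]^{1/2},
\end{equation}
with $C$ independent of $L,R,\delta,\eta$. Under the weight $Z_*$, the particles behave independently up to the times $\tau_i$, in the following sense.

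\begin{lemma}\label{lem:indep}
Let $S\subset\{1,\dots,N\}$. For $i\in S$, let $s_i\le T$ be a stopping time on $\Omega$, and let $B_i\subset\Omega$ be determined by the path up to time $s_i$. Then
\[
\bR\Big[Z_*\prod_{i\in S}\one\{z_i\in B_i,\ s_i(z_i)\le\tau_i\}\Big]\le\prod_{i\in S}P^E(B_i).
\]
\end{lemma}

\begin{proof}
Let $\tilde u_i:=u_i\one_{t>s_i(z_i)}$ for $i\in S$ and $\tilde u_i:=u_i$ otherwise. On the event in question $\tilde u=u$, so $Z_*=Z(\tilde u)$ there.

Let $M_i^t$ be the conditional probability under $\bR$ that $z_i\in B_i$, given the past up to time $t$. By martingale representation, $M_i-M_i^0$ is a stochastic integral against $W_i$, and it is constant after $s_i(z_i)$. Hence $Z^t(\tilde u)$ and the $M_i^t$, $i\in S$, have pairwise vanishing brackets. Their product is a nonnegative local martingale, and its initial value has mean $\prod_{i\in S}P^E(B_i)$.
\end{proof}

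\subsection{The near field}

The following is the central estimate of the paper.

\begin{proposition}\label{prop:near}
For all $L,R\ge1$ and $\eps,\eta\in(0,1]$,
\[
\lim_{\delta\to0}\limsup_{N\to\infty}\frac1N\log\P\Big(H_N^*\le L,\ \#\{i:U_i^T\ge\eta\}\ge\eps N\Big)=-\infty .
\]
\end{proposition}

\begin{proof}
The set $\mathcal N_{L,\delta}$ does not depend on $N$. So it is enough to work on one event $\Cc_E$, with bounds that are uniform in $E$. Let $\mathcal I:=\{i:U_i^T\ge\eta\}$. For $i\in\mathcal I$ we have $\tau_i\le T$ and $U_i^{\tau_i}=\eta$.

\medskip\noindent\textbf{Step 1: removing clusters.}
Let $r_N$ be the power of $2$ with $1\le Nr_N^{5/2}<2^{5/2}$, and take $N$ so large that $r_N\le\delta$. A \emph{cell} of scale $r\in[r_N,\delta]$ is a pair $(s,D)$, where $s\in r\mathbb Z\cap[0,T]$ and $D$ is a dyadic cube of side $r$. There are at most $Cr^{-4}$ cells of scale $r$. Particle $i$ \emph{occupies} the cell if $s<\tau_i$ and $x_i^s\in D$. In that case $|v_i^s|\le R$.

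Go through all the cells in a fixed order. Whenever a cell of scale $r$ is occupied by at least $20Nr^{5/2}$ particles that have not yet been removed, remove all of them. This produces disjoint clusters, at most one for each cell. Let $\Bc_0$ be the event that at least $\eps N/2$ particles are removed.

We sum over all possible families of disjoint clusters, and give each removed particle the weight $\delta^{-1/8}$. By Lemma~\ref{lem:indep} and \eqref{eq:Liouville},
\[
\bR[Z_*\one_{\Bc_0}]\le\delta^{\eps N/16}\prod_{\text{cells}}\Big(1+\sum_{n\ge20Nr^{5/2}}\frac{(C_RNr^3\delta^{-1/8})^n}{n!}\Big).
\]
Since $n!\ge(n/e)^n$ and $r\le\delta$, the $n$th term is at most $(C_Rr^{3/8})^n$. This is at most $r^{n/4}$ once $\delta$ is small in terms of $R$. As $n\ge20$, the inner sum is at most $2r^5$, and the product is at most $\exp(C\sum_rr)\le C$. By \eqref{eq:star},
\begin{equation}\label{eq:B0}
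\P(\Cc_E\cap\Bc_0)\le e^{CN}\delta^{\eps N/32}.
\end{equation}

\medskip\noindent\textbf{Step 2: choosing the test particles.}
Take a configuration outside $\Bc_0$ with $|\mathcal I|\ge\eps N$. At least $\eps N/2$ elements of $\mathcal I$ were not removed. Colour the $N$ particles red or blue by independent fair coins. Each of these elements $i$ has probability at least $\frac14$ of being red and of receiving at least half of the sum $U_i^{\tau_i}$ from blue particles. Hence there is a set $S\subset\mathcal I$ of unremoved particles, with $|S|\ge\eps N/8$, such that
\begin{equation}\label{eq:half}
\frac1N\sum_{j\notin S}\|\kk_\delta(x_i-x_j)\|_{\tau_i}\ge\frac\eta2\qquad\text{for all }i\in S .
\end{equation}
We claim that the near field generated by $S$ satisfies
\begin{equation}\label{eq:G}
\sum_{j=1}^N\|G_j\|^2\le C_RN,\qquad G_j^t:=\frac1N\sum_{i\in S\setminus\{j\}}\kk_\delta(x_i^t-x_j^t)\one_{t<\tau_i}.
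\end{equation}
If $t<\tau_i$ and $|x_i^t-y|\le r$, then at time $r\lfloor t/r\rfloor$ particle $i$ occupies one of $C_R$ cells of scale $r$ near $y$. So, for all $t$, $y$ and $r\in[r_N,\delta]$,
\[
\#\{i\in S:t<\tau_i,\ |x_i^t-y|\le r\}\le C_RNr^{5/2}.
\]
The terms of $G_j^t$ with $|x_i^t-x_j^t|>r_N$ therefore add up to at most $C_R\sum_{r\le\delta}r^{1/2}\le C_R$. There are at most $C_R$ other terms. Applying the Cauchy--Schwarz inequality to those,
\[
\sum_j\|G_j\|^2\le C_RN+\frac{C_R}{N^2}\sum_{i\in S}\sum_{j\ne i}\|\kk_\delta(x_i-x_j)\|_{\tau_i}^2\le C_RN+C_R\sum_{i\in S}(U_i^{\tau_i})^2 .
\]
This proves \eqref{eq:G}.

For a deterministic set $S$, let $\Bc_S$ be the part of $\Cc_E$ on which $S\subset\mathcal I$ and \eqref{eq:half} and \eqref{eq:G} hold. We have shown that
\begin{equation}\label{eq:cover}
\Cc_E\cap\{|\mathcal I|\ge\eps N\}\subset(\Cc_E\cap\Bc_0)\cup\bigcup_{|S|\ge\eps N/8}\Bc_S .
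\end{equation}

\medskip\noindent\textbf{Step 3: decoupling until infection.}
Fix $S$ and an integer $n$, and let $t_m:=mT/n$ for $0\le m\le n$. Define random subsets of $\Omega$ by
\[
A_m:=\Big\{z=(x,v):\ \frac1N\sum_{j\notin S}\|\kk_\delta(x-x_j)\|_{t_m\wedge\tau^R(z)}>\frac\eta4\Big\}.
\]
They increase with $m$, and $A_0=\emptyset$. The set $A_m$ depends only on the paths $(z_j)_{j\notin S}$ up to time $t_m$. Whether $z\in A_m$ depends in addition only on $z$ up to time $t_m$. The healthy particles at time $t_m$ are
\[
S_m:=\{i\in S:z_i\notin A_m\}.
\]
For $t\in(t_m,t_{m+1}]$ we keep only the near field among the other particles:
\[
u_j^t:=\one_{j\notin S_m}\,\frac1N\sum_{l\notin S_m,\ l\ne j}(K-K^\delta)(x_j^t-x_l^t).
\]

Let $\Bc_{S,n}$ be the part of $\Bc_S$ on which each $i\in S$ satisfies $z_i\in A_m$ for some $m$ with $t_m<\tau_i$. By \eqref{eq:half} and continuity in time, almost every configuration in $\Bc_S$ lies in $\Bc_{S,n}$ for all large $n$. Thus $\P(\Bc_S)\le\liminf_n\P(\Bc_{S,n})$.

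Consider a configuration in $\Bc_{S,n}$ and a time $t\in(t_m,t_{m+1}]$. Every $i\in S_m$ has $t<\tau_i$ and $u_i^t=0$, so its contribution to $\sum_j\|F_j-E(x_j)-u_j\|^2$ is controlled by \eqref{eq:before}. For $j\notin S_m$, \eqref{eq:split} gives $|F_j^t-E^t(x_j^t)-u_j^t|\le1+CG_j^t$. By \eqref{eq:G}, Lemma~\ref{lem:Girsanov} therefore applies with $\lambda=C_R$.

Next, on $\{H_N^*\le L\}$ the average length of the curves $x_j$ is at most $T\sqrt{2L}$. Put $a_m:=P^E(A_m)$. Lemma~\ref{lem:line} and Markov's inequality show that, on this event,
\[
a_n\le q:=C_{R,L}\,\delta^{1/2}/\eta .
\]
We take $\delta$ so small that $q<1$. Altogether,
\begin{equation}\label{eq:BSn}
\P(\Bc_{S,n})\le e^{C_RN}\,\bR\big[Z(u)\one\{S_n=\emptyset,\ a_n\le q\}\big]^{1/2}.
\end{equation}

\medskip\noindent\textbf{Step 4: the epidemic.}
We show that the expectation in \eqref{eq:BSn} is at most $q^{|S|}$. Let $\Gc_m$ be the $\sigma$-field generated by $S_m$ and by the paths $(z_j)_{j\notin S_m}$ up to time $t_m$. Let $\Gc_m'$ be generated by $S_m$ and by the same paths up to time $t_{m+1}$. Then $Z^{t_m}(u)$ and $a_m$ are $\Gc_m$-measurable, while $Z^{t_{m+1}}(u)$ and $A_{m+1}$ are $\Gc'_m$-measurable.

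For a fixed $S'\subset S$, the event $\{S_m=S'\}$ is the intersection of $\{z_i\notin A_m\text{ for all }i\in S'\}$ with an event that depends only on $(z_j)_{j\notin S'}$ up to time $t_m$. Since $\bR$ is a product measure, Fubini's theorem gives two facts.
\begin{enumerate}
\item[(a)] Given $\Gc_m$, the increments after $t_m$ of the $W_j$, $j\notin S_m$, are independent Brownian motions. Hence $\bR[Z^{t_{m+1}}(u)\mid\Gc_m]\le Z^{t_m}(u)$.
\item[(b)] Given $\Gc_m'$, the paths $z_i$, $i\in S_m$, are independent with law $P^E(\,\cdot\mid A_m^c)$.
\end{enumerate}
With the convention $0^0=1$, set
\[
Y_m:=Z^{t_m}(u)\,\one_{a_m\le q}\Big(\frac{q-a_m}{1-a_m}\Big)^{|S_m|}.
\]
By (b), each $i\in S_m$ stays in $S_{m+1}$ independently with probability $\frac{1-a_{m+1}}{1-a_m}$. Moreover
\[
\frac{a_{m+1}-a_m}{1-a_m}+\frac{1-a_{m+1}}{1-a_m}\cdot\frac{q-a_{m+1}}{1-a_{m+1}}=\frac{q-a_m}{1-a_m}.
\]
It follows that
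\[
\bR[Y_{m+1}\mid\Gc'_m]=Z^{t_{m+1}}(u)\,\one_{a_{m+1}\le q}\Big(\frac{q-a_m}{1-a_m}\Big)^{|S_m|}.
\]
Since $a_m\le a_{m+1}$, (a) now yields $\bR[Y_{m+1}]\le\bR[Y_m]$. The expectation in \eqref{eq:BSn} is thus at most $\bR[Y_n]\le Y_0=q^{|S|}$.

We combine this with \eqref{eq:B0} and \eqref{eq:cover}, where there are at most $2^N$ sets $S$. The $\limsup$ in the statement is at most
\[
C_R+\max\Big(\frac\eps{32}\log\delta,\ \frac\eps{16}\log q\Big),
\]
which tends to $-\infty$ as $\delta\to0$.
\end{proof}

\subsection{Large velocities}

The energy shows that few particles are fast at any given time. We need to know that few particles are ever fast.

\begin{proposition}\label{prop:fast}
For all $L\ge1$ and $\eps\in(0,1]$,
\[
\lim_{R\to\infty}\limsup_{N\to\infty}\frac1N\log\P\Big(H_N^*\le L,\ \#\{i:\tau^R(z_i)\le T\}\ge\eps N\Big)=-\infty .
\]
\end{proposition}

\begin{proof}
Let $a:=8L(1+T)/\eps$. On $\{H_N^*\le L\}$, all but $\eps N/4$ particles satisfy $|v_i^0|^2+\|v_i\|^2\le a$. Fix a large $R$ and take $\eta=1$. By Proposition~\ref{prop:near} we can choose $\delta$ such that, for large $N$ and after discarding an event of probability $e^{-RN}$, all but $\eps N/4$ particles have $U_i^T<1$. These particles have $\tau_i=\tau^R(z_i)$.

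On what remains of the event in the statement, at least $\eps N/2$ particles have $\tau_i=\tau^R(z_i)$ and $z_i\in B$, with $B$ as in Lemma~\ref{lem:fast}. We apply \eqref{eq:star} and Lemma~\ref{lem:indep} with $s_i=\tau^R\wedge T$, and sum over the set of these particles and over $E\in\mathcal N_{L,\delta}$. By Lemmas~\ref{lem:net} and~\ref{lem:fast}, the probability is at most
\[
e^{-RN}+|\mathcal N_{L,\delta}|\,e^{CN}\big(C_{a,L}R^{-1/2}\big)^{\eps N/4}.
\]
The constants $C$ and $C_{a,L}$ do not depend on $R$ or $\delta$, so the claim follows.
\end{proof}

Choosing first $L$, then $R$ and then $\delta$ in Propositions~\ref{prop:energy}, \ref{prop:fast} and~\ref{prop:near} gives the form used below.

\begin{corollary}\label{cor:good}
For every $M>0$ there is $L$ with the following property. For every $\eps>0$ there are $R$ and $\delta\le\eps$ such that, for large $N$ and with probability at least $1-e^{-MN}$, we have $H_N^*\le L$ and all but $\eps N$ particles satisfy
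\begin{equation}\label{eq:good}
\sup_{t\le T}|v_i^t|<R,\qquad\frac1N\sum_{j\ne i}\|\kk_\delta(x_i-x_j)\|\le\eps .
\end{equation}
\end{corollary}

\section{Upper bounds}\label{sec:upper}

We keep Assumption~\ref{ass}. Corollary~\ref{cor:good} controls the force on most particles, but it gives no uniform integrability. For this reason we record the noise along with the trajectories, and work with
\[
\Pi_N:=\frac1N\sum_i\delta_{(z_i,w_i)}\in\Pc(\mathcal X),\qquad\mathcal X:=\Omega\times C([0,T],\R^3).
\]
Let $\mathcal M_L$ be the closed set of $\Pi\in\Pc(\mathcal X)$ with $\int\sup_t|w^t|^2\dd\Pi\le L$. The supremum of a Brownian motion has Gaussian tails, so for each $M$ there is $L$ with $\P(\Pi_N\notin\mathcal M_L)\le e^{-MN}$.

\subsection{Exponential tightness}

\begin{proposition}\label{prop:tight}
For every $M>0$ there is a compact $\mathscr K\subset\Pc(\mathcal X)$ with $\P(\Pi_N\notin\mathscr K)\le e^{-MN}$ for all $N$.
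\end{proposition}

\begin{proof}
If particle $i$ satisfies \eqref{eq:good}, then $\|F_i\|\le C_\delta$ by \eqref{eq:split}. So $v_i-\sqrt{2\sigma}w_i$ is bounded in $C^{1/2}([0,T])$ by $C_{R,\delta}$. If also $w_i$ lies in a given compact set, then $(z_i,w_i)$ lies in a compact subset of $\mathcal X$. The number of $w_i$ outside a compact set is binomial, with a parameter as small as we wish.

By Corollary~\ref{cor:good}, for each $m\ge1$ there is therefore a compact $\mathcal K_m\subset\mathcal X$ with
\[
\P\big(\Pi_N(\mathcal K_m^c)>1/m\big)\le e^{-(M+m)N}
\]
for all large $N$. Enlarging $\mathcal K_m$ takes care of the finitely many other $N$. The set $\mathscr K:=\bigcap_m\{\Pi:\Pi(\mathcal K_m^c)\le1/m\}$ is compact by Prokhorov's theorem, and a union bound concludes.
\end{proof}

\subsection{Local upper bound}

Define the local rate
\[
\Lambda(\Pi):=-\lim_{\eps\to0}\limsup_{N\to\infty}\frac1N\log\P\big(\Pi_N\in B_\eps(\Pi)\big).
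\]
It is lower semi-continuous by construction. A \emph{test process} is a finite sum $\phi^t(z)=\sum_l\phi_l(z)\one_{(s_l,s_{l+1}]}(t)$, where each $\phi_l:\Omega\to\R^3$ is bounded, continuous, and depends only on the path up to time $s_l$. Put
\[
\mathcal S(\Pi,\phi):=\int\Big(\int_0^T\phi^t(z)\cdot\mathrm dw^t-\frac12\|\phi(z)\|^2\Big)\dd\Pi(z,w).
\]
This is a continuous function of $\Pi$ on each $\mathcal M_L$. Whatever the initial law, the exponential martingale gives
\begin{equation}\label{eq:expmart}
\E\big[e^{N\mathcal S(\Pi_N,\phi)}\mid z_1^0,\dots,z_N^0\big]=1 .
\end{equation}

The next lemma is where we pass to the limit in the singular force.

\begin{lemma}\label{lem:ident}
Let $\Lambda(\Pi)<\infty$ and let $\mu$ be the first marginal of $\Pi$. Then $\Pi\in\mathcal M_L$ for some $L$, $\mu$ is admissible, and $A(\mu)\le\sup_\phi\mathcal S(\Pi,\phi)$.
\end{lemma}

\begin{proof}
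Take $M>\Lambda(\Pi)$ and $m\ge1$, and apply Corollary~\ref{cor:good} with $\eps=2^{-m}$. Let $\delta_m$ be the length it provides. The exceptional events have probability $O(e^{-MN})$, so they cannot exhaust any neighbourhood of $\Pi$. Hence, along a subsequence of $N$, there are realizations of \eqref{eq:SDE} with $\Pi_N\to\Pi$ which satisfy the conclusion of the corollary and $\Pi_N\in\mathcal M_L$. In particular $\Pi\in\mathcal M_L$. Truncating $g$ and $|v|^2$ shows that $\sup_tH(\mu^t)\le L$.

Let $0\le h\le\kk_{\delta_m}$ be bounded and Lipschitz. The functions $z\mapsto\int\|h(x-x')\|\dd\mu_N(z')$ converge uniformly to their analogue for $\mu$. At a particle satisfying \eqref{eq:good} they are at most $2^{-m}+C_h/N$. By the Portmanteau theorem, and then monotone convergence as $h\uparrow\kk_{\delta_m}$,
\begin{equation}\label{eq:id1}
\mu\Big(z:\int\|\kk_{\delta_m}(x-x')\|\dd\mu(z')>2^{-m}\Big)\le2^{-m}.
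\end{equation}
Likewise $K^{\delta_m}*\rho_N\to K^{\delta_m}*\rho_\mu$ uniformly. So \eqref{eq:SDE}, \eqref{eq:split} and \eqref{eq:good} give
\begin{equation}\label{eq:id2}
\Pi\Big(\sup_{t\le T}\Big|v^t-v^0-\int_0^t\big(K^{\delta_m}*\rho_\mu^s(x^s)-v^s\big)\dd s-\sqrt{2\sigma}w^t\Big|>C2^{-m}\Big)\le2^{-m}.
\end{equation}
By \eqref{eq:id1}, Minkowski's inequality and the Borel--Cantelli lemma, $\|(\kk_{\delta_m}*\rho_\mu)(x)\|\to0$ almost surely. Thus $\mu$ is admissible, and \eqref{eq:id2} yields
\[
v^t=v^0+\int_0^t\big(E_\mu^s(x^s)-v^s\big)\dd s+\sqrt{2\sigma}\,w^t\qquad\Pi\text{-a.s.}
\]
In particular, $w$ is an adapted function of $z$. By Sanov's theorem and $\Lambda(\Pi)<\infty$, the law of $w$ is absolutely continuous with respect to Wiener measure. So $w$ has the quadratic variation of a standard Brownian motion.

Suppose that $s:=\sup_\phi\mathcal S(\Pi,\phi)$ is finite. Optimizing over multiples of $\phi$ gives
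\[
\Big|\E_\mu\int_0^T\phi^t\cdot\mathrm dw^t\Big|^2\le2s\,\E_\mu\|\phi\|^2 .
\]
By the Riesz representation theorem there is a predictable $\psi$ with $\E_\mu\|\psi\|^2\le2s$ such that $\E_\mu\int\phi^t\cdot(\mathrm dw^t-\psi^t\dd t)=0$ for all test processes. So $w^t-\int_0^t\psi$ is a continuous martingale, and by L\'evy's theorem it is a Brownian motion. This is \eqref{eq:controlled} with $b=\sqrt{2\sigma}\psi$, and $A(\mu)=\frac12\E_\mu\|\psi\|^2\le s$.
\end{proof}

\begin{proof}[Proof of Items~\ref{it:tight} and~\ref{it:upper} in Theorem~\ref{thm:LDP}]
Item~\ref{it:tight} follows from Proposition~\ref{prop:tight}. We claim that $\Lambda(\Pi)\ge I(\mu)$ whenever $\Pi$ has first marginal $\mu$. We may assume that $\Lambda(\Pi)<\infty$. By \eqref{eq:expmart},
\[
\P\big(\Pi_N\in B_\eps(\Pi)\big)\le\P(\Pi_N\notin\mathcal M_L)+\exp\Big(-N\inf_{B_\eps(\Pi)\cap\mathcal M_L}\mathcal S(\cdot,\phi)\Big)\,\P\big(\mu_N^0\in B_\eps(\mu^0)\big).
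\]
Letting $N\to\infty$, $\eps\to0$ and $L\to\infty$ in this order, we get $\Lambda(\Pi)\ge J(\mu^0)+\mathcal S(\Pi,\phi)$. The claim follows from Lemma~\ref{lem:ident}.

Now let $F$ be closed and $c<\inf_FI$. Take $\mathscr K$ from Proposition~\ref{prop:tight} with $M>c$. The elements of $\mathscr K$ with first marginal in $F$ form a compact set. By the claim, this set is covered by finitely many open balls, each of probability at most $e^{-cN}$ for large $N$. By compactness of $\mathscr K$, the same balls cover all elements of $\mathscr K$ whose first marginal is within some distance $\eps>0$ of $F$. This proves the second inequality of Item~\ref{it:upper} and, with $F=\{\mu\}$, the first.
\end{proof}

\section{Mean-field limit}\label{sec:MFL}

We first relate Lagrangian solutions to the partial differential equation.

\begin{lemma}\label{lem:solutions}
Let $\mu$ be a Lagrangian solution whose initial datum is a density $f_0$. Then each $\mu^t$ has a density $f^t$. If $f_0$ is bounded, $f$ is a bounded distributional solution of \eqref{eq:VPFP}. If there is a strong solution $\bar f$ with datum $f_0$, then $f=\bar f$ and $\mu$ is uniquely determined.
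\end{lemma}

\begin{proof}
Let $E_\delta:=K^\delta*\rho_\mu$. Let $P_\delta$ be the law of \eqref{eq:linear} with field $E_\delta$ and initial density $f_0$, and let $f_\delta^t$ be its marginal densities. By admissibility and dominated convergence, $\|(E_\delta-E_\mu)(x)\|\to0$ $\mu$-almost surely.

Let $\zeta$ be the first time at which $\|(E_\delta-E_\mu)(x)\|_t$ reaches a given $\eta\in(0,1]$. Use Girsanov's theorem to replace the drift $E_\mu$ by $E_\delta$ up to time $\zeta$. This changes $\mu$ by at most $C\eta$ in total variation. Under the new measure, the path agrees up to time $\zeta$ with a process of law $P_\delta$. Hence $\|P_\delta-\mu\|_{TV}\le C\eta+C\mu(\zeta\le T)$, and so
\begin{equation}\label{eq:TV}
\|P_\delta-\mu\|_{TV}\to0\qquad\text{as }\delta\to0 .
\end{equation}
In particular $\mu^t$ has a density $f^t$, and $f^t\le e^{3t}\|f_0\|_{L^\infty}$.

If $f_0$ is bounded, interpolation with the kinetic energy bounds $\rho_\mu^t$ in $L^{5/3}$. Then $E_\mu^t$ is bounded in $L^{15/4}$, so $fE_\mu$ is integrable. It\^o's formula now gives \eqref{eq:VPFP}.

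Finally, let $\bar E$ be the field of $\bar f$. The difference $f_\delta-\bar f$ solves the linear Fokker--Planck equation with the smooth field $E_\delta$, zero initial datum, and source $(\bar E-E_\delta)\cdot\nabla_v\bar f$. That equation is a contraction in $L^1$, so
\[
\|f_\delta^t-\bar f^t\|_{L^1}\le\int_0^t\|\bar E^s-E_\delta^s\|_{L^1(\T^3)}\|\nabla_v\bar f^s\|_{L^\infty_xL^1_v}\dd s .
\]
Since $K$ is integrable, $\|\bar E^s-E_\delta^s\|_{L^1(\T^3)}\le C\|\bar f^s-f^s\|_{L^1}+C\delta$. Letting $\delta\to0$ and applying Gr\"onwall's inequality gives $f=\bar f$. The fields $E_\delta$ are then determined by $\bar f$, and \eqref{eq:TV} determines $\mu$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:MFL}]
Let $\P'$ denote the law of the system started from $p_N$. Let $\P$ and $\Lambda$ refer to the system started from the density proportional to $e^{-NH_N}$, which is of Gibbs type. By \eqref{eq:free}, the relative entropy of the two initial laws is at most $C_1N$ for some $C_1$. The same then holds for $\Ent(\P'|\P)$. By the entropy inequality,
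\begin{equation}\label{eq:transfer}
\P(\Bc)\le e^{-MN}\quad\Longrightarrow\quad\P'(\Bc)\le(C_1+1)/M .
\end{equation}
By Proposition~\ref{prop:tight}, the laws of $\Pi_N$ under $\P'$ are thus tight. Let $\mathfrak P$ be a limit point.

Any compact subset of $\{\Lambda>M\}$ has an open neighbourhood $O$ with $\P(\Pi_N\in O)\le e^{-MN}$ for large $N$. By \eqref{eq:transfer} and the Portmanteau theorem, $\mathfrak P(\Lambda>M)\le(C_1+1)/M$. So $\Lambda<\infty$ holds $\mathfrak P$-almost surely.

By the law of large numbers, $\P'(\Pi_N\in\mathcal M_L)\to1$ for some $L$, and so $\mathfrak P(\mathcal M_L)=1$. By \eqref{eq:expmart}, $\P'(\mathcal S(\Pi_N,\phi)>\kappa)\le e^{-\kappa N}$ for every $\kappa>0$. Hence each of the relatively open sets $\{\Pi\in\mathcal M_L:\mathcal S(\Pi,\phi)>0\}$ is $\mathfrak P$-null. By separability, so is their union over $\phi$. Lemma~\ref{lem:ident} now shows that $A(\mu)=0$ almost surely. Since also $\mu^0=f_0$, this proves Item~\ref{it:limit}. Items~\ref{it:weak} and~\ref{it:unique} then follow from Lemma~\ref{lem:solutions}.

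Under the hypotheses of Item~\ref{it:conc}, Theorem~\ref{thm:LDP} applies to $\P'$ itself, and $I(\mu)>0$ for all $\mu\ne\bar\mu$. By exponential tightness it suffices to treat a compact subset of the complement of $B_\eps(\bar\mu)$. By the local upper bound, such a set is covered by finitely many balls of exponentially small probability.
\end{proof}

\section{Lower bounds}\label{sec:lower}

Let the initial data be given by \eqref{eq:Gibbs}. Fix $\mu\in\A$ with $I(\mu)<\infty$, let $b$ be its control, and let $f$ be the density of $\mu^0$. We compare \eqref{eq:SDE} with independent particles of law $\mu$. The difference between the two drifts is
\[
c_i:=F_i-E_\mu(x_i)-b(z_i).
\]
Since $\|E_\mu(x)+b\|<\infty$ almost surely, Girsanov's theorem and localization show that $\mu\ll P^0$, where $P^0$ is the law of \eqref{eq:linear} with $E=0$. The mean length of a path under $\mu$ is finite. By Lemma~\ref{lem:line} with $\delta=1$, there are therefore no collisions under $\mu^{\otimes N}$, and
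\begin{equation}\label{eq:finite}
\int\|\kk(x-x')\|\dd\mu(z')<\infty\qquad\text{for $\mu$-almost every }z .
\end{equation}

\subsection{Configurations with the correct cost}

A single encounter at distance $1/N$ contributes an amount of order $N$ to $\sum_i\|c_i\|^2$, and such encounters do occur in an independent sample. We avoid them by sampling slightly too many particles and deleting some.

\begin{lemma}\label{lem:deletion}
For $\eps>0$, let $\mathcal D_N\subset\Omega^N$ be the event on which $\mu_N\in B_\eps(\mu)$ and
\begin{gather}
\frac1{4\sigma N}\sum_i\|c_i\|^2\le A(\mu)+\eps,\label{eq:D1}\\
\frac1N\sum_i\log\frac f\gamma(z_i^0)+\frac\theta{2N^2}\sum_{i\ne j}g(x_i^0-x_j^0)\le\Ent(f|\gamma)+\theta\Ec(f)+\eps .\label{eq:D2}
\end{gather}
Then $\mu^{\otimes N}(\mathcal D_N)=e^{-o(N)}$.
\end{lemma}

\begin{proof}
Since $\mu\in\A$, the quantity $e(\delta):=\int_0^T\!\int(\kk_\delta*\rho_\mu^t)^2\dd\rho_\mu^t\dd t$ tends to $0$ with $\delta$. Fix $\delta\le\frac14$ and $\kappa\in(0,1)$, and draw $N':=\lceil(1+\kappa)N\rceil$ independent paths of law $\mu$.

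Given $z_i$, the variables $\|\kk_\delta(x_i-x_j)\|$, $j\ne i$, are independent and identically distributed, with finite mean by \eqref{eq:finite}. Their sum is $O(N)$ and their maximum is $o(N)$, almost surely. So with probability tending to one, at least $N$ indices $i\le N'$ satisfy
\begin{equation}\label{eq:diag}
\frac1{N^2}\sum_{j\le N',\ j\ne i}\|\kk_\delta(x_i-x_j)\|^2\le\kappa .
\end{equation}
Keep exactly $N$ of these indices, and form $\mu_N$, $F_i$ and $c_i$ from them.

Expand the square of the near field. The diagonal terms are bounded by \eqref{eq:diag}. The other terms are nonnegative, so they are bounded by the corresponding sum over the whole sample:
\[
\frac1N\sum_i\Big\|\frac1N\sum_{j\ne i}\kk_\delta(x_i-x_j)\Big\|^2\le\kappa+\frac1{N^3}\sum_{\substack{i,j,l\le N'\\\text{distinct}}}\int_0^T\kk_\delta(x_i^t-x_j^t)\kk_\delta(x_i^t-x_l^t)\dd t .
\]
By the law of large numbers for U-statistics, the last term tends to $(1+\kappa)^3e(\delta)$. In the same way $\frac1N\sum_i\|(\kk_\delta*\rho_\mu)(x_i)\|^2\le2e(\delta)+o(1)$, where $o(1)$ tends to zero in probability. The deletion moves the empirical measure by at most $C\kappa+o(1)$ in total variation, so $|K^\delta*(\rho_N-\rho_\mu)|\le C_\delta\kappa+o(1)$ uniformly. With \eqref{eq:split}, these bounds give
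\[
\frac1N\sum_i\|F_i-E_\mu(x_i)\|^2\le Ce(\delta)+C_\delta\kappa+o(1).
\]
Also $\frac1{4\sigma N}\sum_i\|b(z_i)\|^2\le(1+\kappa)A(\mu)+o(1)$. Thus \eqref{eq:D1} holds with probability tending to one, provided that first $\delta$ and then $\kappa$ are small enough.

For small $\kappa$ the same is true of the condition $\mu_N\in B_\eps(\mu)$ and of \eqref{eq:D2}. For the latter, use the law of large numbers, the positivity of $g$, and the fact that deleting a fraction $\kappa$ of the sample changes the average of the integrable function $\log(f/\gamma)$ by an amount that vanishes with $\kappa$.

So for large $N$, with probability at least $\frac12$, some $N$ of the $N'$ paths form a configuration in $\mathcal D_N$. A union bound gives $\mu^{\otimes N}(\mathcal D_N)\ge\frac12\binom{N'}N^{-1}$. Since $\kappa$ is arbitrarily small, the lemma follows.
\end{proof}

\subsection{Tilting}

\begin{proof}[Proof of Item~\ref{it:lower} in Theorem~\ref{thm:LDP}]
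Under $\mu^{\otimes N}$, let $B_i$ be the Brownian motions in \eqref{eq:controlled}, and set
\[
M^t:=\frac1{\sqrt{2\sigma}}\sum_i\int_0^tc_i^s\cdot\mathrm dB_i^s,\qquad\text{so that}\qquad\frac12\langle M\rangle^T=\frac1{4\sigma}\sum_i\|c_i\|^2 .
\]
Stop when $\langle M\rangle$ reaches $n$ or two particles come within distance $1/n$, and weight $\mu^{\otimes N}$ by the stopped exponential of $M$. By Girsanov's theorem, the paths then solve \eqref{eq:SDE} up to the stopping time. We use pathwise uniqueness, let $n\to\infty$, and reweight the initial data. With $p_N$ denoting the density \eqref{eq:Gibbs}, this gives
\[
\P\big(\mu_N\in B_\eps(\mu)\big)\ge\int_{\mathcal D_N}\frac{p_N}{f^{\otimes N}}(z_1^0,\dots,z_N^0)\,e^{M^T-\frac12\langle M\rangle^T}\dd\mu^{\otimes N}.
\]
On $\mathcal D_N$ we have $\frac12\langle M\rangle^T\le N(A(\mu)+\eps)$. By \eqref{eq:static} and \eqref{eq:D2}, the ratio of densities there is at least $e^{-N(J(f)+\eps+o(1))}$. The exponential martingale inequality gives
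\[
\mu^{\otimes N}\big(\mathcal D_N\cap\{M^T<-\eps N\}\big)\le\exp\Big(-\frac{\eps^2N}{4(A(\mu)+\eps)}\Big).
\]
By Lemma~\ref{lem:deletion}, this is negligible compared with $\mu^{\otimes N}(\mathcal D_N)$. Therefore
\[
\liminf_{N\to\infty}\frac1N\log\P\big(\mu_N\in B_\eps(\mu)\big)\ge-I(\mu)-3\eps .
\]
If $\mu$ belongs to the open set $O$, then $B_\eps(\mu)\subset O$ for all small $\eps$. Letting $\eps\to0$ and optimizing over $\mu\in O\cap\A$ completes the proof.
\end{proof}

{\small
\begin{thebibliography}{HHMT}

\bibitem[ACF]{ACF} L. Ambrosio, M. Colombo and A. Figalli. On the Lagrangian structure of transport equations: the Vlasov--Poisson system. \emph{Duke Math. J.} 166, 2017.

\bibitem[B\/DF]{BDF} A. Budhiraja, P. Dupuis and M. Fischer. Large deviation properties of weakly interacting processes via weak convergence methods. \emph{Ann. Probab.} 40, 2012.

\bibitem[BDJ]{BDJ} D. Bresch, M. Duerinckx and P.-E. Jabin. A duality method for mean-field limits with singular interactions. arXiv:2402.04695.

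\bibitem[BJS]{BJS} D. Bresch, P.-E. Jabin and J. Soler. A new approach to the mean-field limit of Vlasov--Fokker--Planck equations. arXiv:2203.15747.

\bibitem[CCS]{CCS} J. A. Carrillo, Y.-P. Choi and S. Salem. Propagation of chaos for the Vlasov--Poisson--Fokker--Planck equation with a polynomial cut-off. \emph{Commun. Contemp. Math.} 21, 2019.

\bibitem[CG]{CG} C. Chen and H. Ge. Sample-path large deviation principle for a 2-D stochastic interacting vortex dynamics with singular kernel. Preprint, 2022.

\bibitem[DG]{DG} D. A. Dawson and J. G\"artner. Large deviations from the McKean--Vlasov limit for weakly interacting diffusions. \emph{Stochastics} 20, 1987.

\bibitem[DJ]{DJ} M. Duerinckx and P.-E. Jabin. A duality method for mean-field limits with singular interactions: the 2D Vlasov--Poisson equation and fluctuations. arXiv:2608.04104.

\bibitem[DL]{DL} R. J. DiPerna and P.-L. Lions. Solutions globales d'\'equations du type Vlasov--Poisson. \emph{C. R. Acad. Sci. Paris S\'er. I} 307, 1988.

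\bibitem[DPZ]{DPZ} M. H. Duong, M. A. Peletier and J. Zimmer. GENERIC formalism of a Vlasov--Fokker--Planck equation and connection to large-deviation principles. \emph{Nonlinearity} 26, 2013.

\bibitem[FHM]{FHM} N. Fournier, M. Hauray and S. Mischler. Propagation of chaos for the 2D viscous vortex model. \emph{J. Eur. Math. Soc.} 16, 2014.

\bibitem[FW]{FW} X. Feng and Z. Wang. Modulated Gibbs measure and mean-field limit for 3D Vlasov--Poisson--Fokker--Planck equations. arXiv:2609.08640.

\bibitem[GZ]{GZ} D. Garc\'ia-Zelada. A large deviation principle for empirical measures on Polish spaces: application to singular Gibbs measures. \emph{Ann. Inst. Henri Poincar\'e Probab. Stat.} 55, 2019.

\bibitem[HC]{HC} E. Hess-Childs. Large deviation principles for singular Riesz-type diffusive flows. arXiv preprint, December 2023.

\bibitem[HHMT]{HHMT} J. Hoeksema, T. Holding, M. Maurelli and O. Tse. Large deviations for singularly interacting diffusions. \emph{Ann. Inst. Henri Poincar\'e Probab. Stat.} 60, 2024.

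\bibitem[HJ]{HJ} M. Hauray and P.-E. Jabin. Particle approximation of Vlasov equations with singular forces: propagation of chaos. \emph{Ann. Sci. \'Ec. Norm. Sup\'er.} 48, 2015.

\bibitem[HLP]{HLP} H. Huang, J.-G. Liu and P. Pickl. On the mean-field limit for the Vlasov--Poisson--Fokker--Planck system. \emph{J. Stat. Phys.} 181, 2020.

\bibitem[JTT]{JTT} J.-F. Jabir, D. Talay and M. Toma\v sevi\'c. Mean-field limit of a particle approximation of the one-dimensional parabolic-parabolic Keller--Segel model without smoothing. \emph{Electron. Commun. Probab.} 23, 2018.

\bibitem[JW1]{JW1} N. Jiang and J. Wu. Quantitative propagation of chaos in total variation for unregularized Vlasov--Riesz--Fokker--Planck systems. arXiv:2609.23709.

\bibitem[JW2]{JW2} N. Jiang and J. Wu. Quantitative propagation of chaos for the repulsive Vlasov--Riesz--Fokker--Planck equation with rough initial data. arXiv:2610.40422.

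\bibitem[KO]{KO} C. Kipnis and S. Olla. Large deviations from the hydrodynamical limit for a system of independent Brownian particles. \emph{Stochastics Stochastics Rep.} 33, 1990.

\bibitem[KOV]{KOV} C. Kipnis, S. Olla and S. R. S. Varadhan. Hydrodynamics and large deviation for simple exclusion processes. \emph{Comm. Pure Appl. Math.} 42, 1989.

\bibitem[NN]{NN} P. T. Nam and T. T. Nguyen. Propagation of chaos with singular potentials: a weighted duality approach. arXiv:2611.25687.

\bibitem[Se]{Se} T. Sellke. On the asymptotic distribution of the size of a stochastic epidemic. \emph{J. Appl. Probab.} 20, 1983.

\end{thebibliography}
}

\end{document}
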